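\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\cP{\mathcal P}
\def\cC{\mathcal C}
\def\cU{\mathcal U}
\def\cW{\mathcal W}
\def\eps{\varepsilon}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}

\title[A square root threshold for horocycles]{A square root threshold for the horocyclic flow on arbitrary hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On any nonelementary hyperbolic surface, we prove that an ergodic Radon measure of the horocyclic flow comes from a periodic orbit or from a positive eigenfunction of the Laplacian, provided that its typical orbits spend a time at least $T^{1/2+\eps}$ in a compact set before time $T$, for arbitrarily large $T$. We deduce this from a theorem on individual orbits: under the same growth condition, corrected for the thin part, a half-horocycle is dense, and the limit distributions of the corresponding arcs are mixtures of eigenfunction measures. The exponent $1/2$ is optimal in all these statements.
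\end{abstract}
\maketitle

\section{Introduction}

The horocyclic flow $(h^s)$ of a hyperbolic surface $S$ of finite area is rigid: its nonperiodic half-orbits are dense \cite{Hedlund} and equidistributed \cite{F,DS}. The picture is also complete when $S$ is geometrically finite. Burger \cite{Burger} and Roblin \cite{Roblin} classified the invariant Radon measures. Schapira \cite{Scha05,Scha09} determined which half-horocycles $(h^sv)_{s\ge0}$ are dense, and proved that these are equidistributed.

In \cite{Scha09}, she asked what becomes of half-horocycles on general surfaces. A full horocycle is dense exactly when it is based at a horospherical point \cite{Eberlein,Dalbo}. Its two halves behave alike under a geometric assumption, but not in general \cite{Scha11}. Generic points are known on abelian covers of compact surfaces \cite{SScha}.

For measures, the model is the family of Babillot and Ledrappier \cite{BL,Bab}. Call a nonzero $(h^s)$-invariant Radon measure $m$ on $T^1S$ {\em conformal of dimension $\delta$} if
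$$
m(f\circ g^t)=e^{(\delta-1)t}\,m(f)\quad\text{for all } t\in\R \text{ and } f\in C_c(T^1S),
$$
where $(g^t)$ is the geodesic flow. These measures come from conformal densities on the circle, hence from positive eigenfunctions of the Laplacian. Apart from measures carried by a single orbit, all ergodic Radon measures are conformal on regular covers of finite area surfaces \cite{Sar04,LS} and on Sarig's weakly tame surfaces \cite{Sar10}. Landesberg and Lindenstrauss \cite{LL} extended this to other surfaces and to higher dimension; see \cite{CK} for higher rank. All these results rely on loops of bounded length along typical geodesic rays. Some hypothesis is needed: Dal'bo, Farre, Landesberg and Minsky \cite{DFLM} recently found conservative ergodic Radon measures that are singular to all their images under the geodesic flow.

In this paper we make no assumption on the surface. We show that rigidity is forced by the {\em frequency of returns} of the horocycle, and we find the exact threshold. For $v\in T^1S$, $T\ge 1$ and a compact set $K\subset T^1S$, put
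$$
N(v,T,K)=\mathrm{Leb}\,\{s\in[0,T]:\ h^sv\in K\}.
$$
Let $\rho(v,T)$ be the minimum of $1$ and the injectivity radius of $S$ at the basepoint of $g^{-\log T}v$. Our condition is
\begin{equation}\label{star}
N(v,T,K)\ \ge\ T^{\frac12+\eps}\,\rho(v,T)^{-\frac12}.\tag{$*$}
\end{equation}
The last factor is harmless if the injectivity radius of $S$ is bounded below. It cannot be omitted in the next two theorems, as periodic horocycles show. Let $\E$ denote the nonwandering set of $(h^s)$.

\begin{thm}\label{density}
Let $S$ be a nonelementary hyperbolic surface and $v\in T^1S$. Assume that, for some compact set $K$ and some $\eps>0$, condition \eqref{star} holds for arbitrarily large $T$. Then the half-horocycle $(h^sv)_{s\ge0}$ is dense in $\E$.
\end{thm}

One cannot expect the arcs to have a single limit distribution. Already on abelian covers, the limit is governed by an asymptotic cycle which need not exist \cite{SScha}. We prove that the arcs are relatively compact and describe their limits. By a {\em mixture} of conformal measures we mean a Radon measure $\int m\,dP(m)$, where $P$ is a probability measure on the set of conformal measures.

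\begin{thm}\label{equidistribution}
For every $\eps>0$ there is $\delta_0>0$ with the following property. Let $S$ be a nonelementary hyperbolic surface, $K\subset T^1S$ a compact set, and $(v_j,T_j)$ a sequence of pairs satisfying \eqref{star}, with $T_j\to\infty$. Then there is a mixture $\mu$ of conformal measures of dimension at most $\delta_0$ such that, along a subsequence,
$$
\frac{\int_0^{T_j}f(h^sv_j)\,ds}{\int_0^{T_j}\psi(h^sv_j)\,ds}\longrightarrow\frac{\mu(f)}{\mu(\psi)}
$$
for all $f,\psi\in C_c(T^1S)$ with $\psi\ge0$ not identically zero on $\E$. For such $\psi$ we have $\mu(\psi)>0$.
\end{thm}

For invariant measures, the injectivity radius disappears from the statement.

\begin{thm}\label{classification}
Let $S$ be a nonelementary hyperbolic surface and $\mu$ an ergodic $(h^s)$-invariant Radon measure on $T^1S$. Then at least one of the following holds.
\begin{enumerate}
\item The measure $\mu$ is carried by a periodic horocycle.
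\item The measure $\mu$ is conformal.
\item For $\mu$-almost every $v$ and every compact set $K$, we have $N(v,T,K)\le T^{\frac12+o(1)}$ as $T\to\infty$.
\end{enumerate}
\end{thm}

None of these theorems remains true with an exponent smaller than $1/2$.

\begin{thm}\label{sharp}
There are a hyperbolic surface $S$ of the first kind, a compact set $K\subset T^1S$ and an ergodic invariant Radon measure $\mu$, giving no mass to any single orbit, with the following properties. The measure $g^t_*\mu$ is singular to $\mu$ for every $t\ne0$. For $\mu$-almost every $v$, the horocycle of $v$ is not dense, $\inf_{T\ge 1}\rho(v,T)>0$, and $N(v,T,K)=T^{\frac12+o(1)}$.
\end{thm}

Theorem \ref{classification} does not contain the results of \cite{Sar10,LL}, which allow slow growth under a geometric hypothesis. In exchange it needs no short loops, and applies when the injectivity radius tends to infinity along typical rays. On a convex-cocompact surface with critical exponent $\delta_\Gamma$, typical orbits have $N(v,T,K)=T^{\delta_\Gamma+o(1)}$. So \eqref{star} extends the hypothesis $\delta_\Gamma>1/2$ of Burger's theorem, although our proof is not spectral.

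Here is the origin of the exponent. The returns of an arc of length $T$ to a compact set have distinct times, which range over $[0,T]$. They also have distinct transverse positions, at resolution $1/T$. Each of these two sets is organized in a tree with about $\log T$ levels. If there are many more than $\sqrt T$ returns, each tree branches at more than half of its levels, so that both branch at a common level. This is exactly what is needed to run Ratner's shearing argument \cite{Ratner}. The need to match two scales is familiar from Lindenstrauss's low entropy method \cite{Lin} and from the window theorem of Mohammadi and Oh \cite{MO}. Magnifying a measure at a typical point and scale is an idea of Furstenberg \cite{Fur70}. The example of Theorem \ref{sharp} makes the two trees branch in turn; it is a version with many branches of the weaving construction of \cite{DFLM}.

Section \ref{prelim} contains preliminaries, and Section \ref{branching} the counting argument. Theorems \ref{density} and \ref{equidistribution} are proved in Section \ref{shear}, Theorem \ref{classification} in Section \ref{measures}, and Theorem \ref{sharp} in Section \ref{example}.

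\section{Preliminaries}\label{prelim}

\subsection*{Hyperbolic geometry}
We write $S=\Gamma\backslash\H$, where $\Gamma$ is a nonelementary torsion-free discrete subgroup of $G=PSL(2,\R)$, and we identify $T^1S$ with $\Gamma\backslash G$. For $g\in G$, let $|g|$ be the hyperbolic distance from $i$ to $g\cdot i$. For $v\in T^1S$, let $d(v)$ be the distance in $S$ from the basepoint of $v$ to the image of $i$. Thus $|d(vg)-d(v)|\le|g|$. The set $\E$ consists of the vectors whose negative endpoint lies in the limit set of $\Gamma$. We shall use a standard consequence of the Margulis lemma.

\begin{fact}\label{margulis}
If the injectivity radius at the image of $y\in\H$ is at least $\rho$, with $\rho\le1$, then any ball of radius $4$ contains $O(1/\rho)$ points of $\Gamma y$.
\end{fact}

\subsection*{Geodesic and horocyclic flows}
Put
$$
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
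n_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}.
$$
The flows are $g^tv=va_t$ and $h^sv=vn_s$. We have $n_sa_t=a_tn_{se^t}$ and $u_ra_t=a_tu_{re^{-t}}$. If $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ and $A+Bs>0$, a direct computation gives
\begin{equation}\label{shearing}
g\,n_s=n_{H(s)}\,a_{w(s)}\,u_{B/(A+Bs)},\qquad H(s)=\frac{C+Ds}{A+Bs},\quad w(s)=2\log(A+Bs).
\end{equation}
Note that $H'=e^{-w}$.

\subsection*{Measures}
For a nonzero Radon measure $m$, let $\Stab(m)$ be the set of $t$ such that $g^t_*m$ is proportional to $m$. It is a closed subgroup of $\R$. An $(h^s)$-invariant measure is conformal if and only if $\Stab(m)=\R$. In that case, in Hopf coordinates, $m$ is the product of $ds$, of $e^{-\delta t}dt$ and of a $\delta$-conformal density of $\Gamma$. Its projection to $S$ is $F\,d\mathrm{area}$, with $F>0$ and $\Delta F=\delta(\delta-1)F$ \cite{Bab,Sar10}. We shall not need this description.

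\begin{fact}\label{support}
The support of a conformal measure contains $\E$.
\end{fact}

Indeed, this support is invariant under both flows. It therefore corresponds to a nonempty closed $\Gamma$-invariant subset of $\partial\H$, and such a set contains the limit set.

\begin{fact}\label{extremal}
Let $\mu$ be an ergodic invariant Radon measure. If $\int m_x\,dP(x)\le\mu$, where the $m_x$ are invariant Radon measures, then $m_x$ is a multiple of $\mu$ for $P$-almost every $x$.
\end{fact}

Indeed, for every measurable set $X$, the measure $\int_Xm_x\,dP$ has an invariant density with respect to $\mu$, so it is a multiple of $\mu$.

\subsection*{Two results from analysis}
For $F\in L^2(\R)$, let $M_rF(x)=\frac1r\int_x^{x+r}F$, and let
$$
VF(x)=\sup_{0<r_0<\dots<r_l}\Big(\sum_{i=1}^l|M_{r_i}F(x)-M_{r_{i-1}}F(x)|^3\Big)^{1/3}.
$$
Bourgain's variation inequality \cite[Lemma 3.11]{Bourgain} states that
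\begin{equation}\label{variation}
\|VF\|_2=O(\|F\|_2).
\end{equation}
The next fact follows from an integration by parts.

\begin{fact}\label{weak}
Let $\sigma_j$ be signed measures on $[0,a]$ with uniformly bounded total variation. If $\sigma_j([0,t])\to0$ for every $t\in(0,a]$, then $\sigma_j\to0$ weakly.
\end{fact}

\section{Branching of long horocyclic arcs}\label{branching}

In this section and the next, $(v_j,T_j)$ is as in Theorem \ref{equidistribution}. We usually omit the index $j$. Limits and symbols $o(\cdot)$ refer to $j\to\infty$, and $j$ is always assumed to be large.

\subsection*{Constants}
Put $\eta=\eps/6$. Choose an integer $b\ge100$ with $b^\eta\ge8$, and $\theta\in(0,1/2)$ with $(2\theta)^\eta\le1/4$. Define $\Theta$ and $\delta_0$ by
$$
\log\Theta=\frac{12\log b}{\theta\eta},\qquad\delta_0=b^3\log(\Theta^4/\theta).
$$
Finally, choose $L\ge2/\eta$ so large that
\begin{equation}\label{choiceL}
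\mathrm{area}(1/2)\,e^L>\mathrm{area}(2)\,e^{2\delta_0+2},
\end{equation}
where $\mathrm{area}(r)$ is the area of a hyperbolic disc of radius $r$. All these constants depend only on $\eps$. It is essential that $\delta_0$ is fixed before $L$.

\subsection*{Weighted averages}
We do not yet know that the times spent in different compact sets are comparable. We therefore normalize by the weight $\varphi=e^{-Ld(\cdot)}$. Consider the linear span of $C_c(T^1S)$ and of the functions $x\mapsto\varphi(xg)$, $g\in G$. Let $\F$ be its completion for the norm $\|f\|=\sup|f|/\varphi$. Since $\varphi(xg)\le e^{L|g|}\varphi(x)$, the group $G$ acts continuously on the separable Banach space $\F$ by right translations.

Let $\cP$ be the set of positive linear forms $m$ on $\F$ with $m(\varphi)=1$. It is convex and weak-$*$ compact. We give it the distance $\sum_{l\ge1}2^{-l}|m(f_l)-m'(f_l)|$, where $(f_l)$ is dense in the unit ball of $\F$. Let $\cC\subset\cP$ be the compact set of forms $m$ such that, for some $\delta\in[-\delta_0,\delta_0]$,
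$$
m(f\circ h^s)=m(f),\qquad m(f\circ g^t)=e^{(\delta-1)t}m(f)\qquad(f\in\F,\ s,t\in\R).
$$

Let $\lambda$ be the measure $\varphi(h^sv)\,ds$ on $\R$. For $p<q$, define $m_{p,q}\in\cP$ by
$$
m_{p,q}(f)=\frac1{\lambda[p,q]}\int_p^qf(h^sv)\,ds .
$$
Put $Z=\lambda[0,T]$ and $\rho=\rho(v,T)$, and let $n$ be the integer with $b^{n-1}<T\le b^n$. Since $\varphi$ is bounded below on $K$, condition \eqref{star} gives $Z\to\infty$ and
\begin{equation}\label{mass}
Z^2\rho\ge b^{(1+11\eta)n}.
\end{equation}

\subsection*{A counting lemma}
A {\em cell of height $k$} is an interval $[ib^k,(i+1)b^k)$, with $i\in\Z$. Let $\sigma$ be a finite measure on $[0,b^n)$, of total mass $|\sigma|$.

\begin{defn}
Let $1\le k\le n$. A point $x$ is {\em flanked at height $k$} if the cell $I$ of height $k$ containing $x$ has positive measure, and each of the sets $I\cap(-\infty,x-b^{k-1}]$ and $I\cap[x+b^{k-1},+\infty)$ has measure at least $\theta\sigma(I)$.
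\end{defn}

\begin{lem}\label{tree}
Assume that every cell of height $0$ has measure at most $M$. For every $\alpha\in\R$, the set of points flanked at no more than $\alpha n$ heights has measure at most $2^{-n}|\sigma|+Mb^{(\alpha+2\eta)n}$.
\end{lem}

\begin{proof}
Let $I$ be a cell of height $k$ and of positive measure, and consider its $b$ children. Let $J^-$ be the first child, from the left, at which the cumulated mass reaches $\theta\sigma(I)$. Define $J^+$ in the same way from the right. The children strictly to the left of $J^-$ or strictly to the right of $J^+$ are called {\em outer}. Their total mass is at most $2\theta\sigma(I)$. The children $J^-$ and $J^+$, the right neighbour of $J^-$ and the left neighbour of $J^+$ are called {\em special}. Every point of a child that is neither outer nor special is flanked at height $k$.

The points that lie in an outer child at $l$ prescribed heights have measure at most $(2\theta)^l|\sigma|$. Hence those that do so at $\eta n$ heights or more have measure at most $2^n(2\theta)^{\eta n}|\sigma|\le2^{-n}|\sigma|$.

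Outside a null set, any other point flanked at no more than $\alpha n$ heights lies in a special child at all but at most $(\alpha+\eta)n$ heights. Such points occupy at most $2^n4^nb^{(\alpha+\eta)n}\le b^{(\alpha+2\eta)n}$ cells of height $0$.
\end{proof}

\subsection*{The transverse coordinate}
Let $F$ be the set of $p\in[0,T-1]$ with $d(h^pv)\le(\log T)/L$. For the other $p\in[0,T-1]$ we have $\varphi(h^pv)\le1/T$, so that $\lambda([0,T]\setminus F)\le2$. Consider the box
$$
\cU=\{u_\xi a_\tau n_\sigma:\ 0\le\xi<b^{-2},\ |\tau|\le1/10,\ |\sigma|\le1\}.
$$
By a volume count, the set $\{g:|g|\le(\log T)/L\}$ is covered by $O(T^{1/L})$ translates $z\,\cU$. Fix a lift $\tilde v\in G$ of $v$. For $p\in F$, choose measurably $\gamma_p\in\Gamma$ and one of these translates $z_p\,\cU$, so that
\begin{equation}\label{coordinates}
\gamma_p\tilde v\,n_p=z_p\,u_{\xi(p)}a_{\tau(p)}n_{\sigma(p)}\in z_p\,\cU.
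\end{equation}
Two points of $F$ are {\em in the same class} if they have the same $z_p$ and the same integer part of $\log(T-p)$. As $1/L\le\eta/2$, there are at most $b^{\eta n}$ classes.

If $p$ and $r$ are in the same class, then $h^pv=(h^rv)g$, where $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ lies in the bounded set $\cU^{-1}\cU$ and
\begin{equation}\label{entries}
B=e^{-(\tau(p)+\tau(r))/2}\big(\xi(p)-\xi(r)\big),\qquad A=e^{(\tau(p)-\tau(r))/2}+B\sigma(p).
\end{equation}

\begin{lem}\label{separation}
The points $p$ of a given class such that $\xi(p)$ lies in a given interval $[\xi_0,\xi_0+1/T]$ have $\lambda$-measure $O(1/\rho)$.
\end{lem}

\begin{proof}
Write $z=z_p$ and $t=\log T$, and multiply \eqref{coordinates} on the right by $a_{-t}$. We get
$$
\gamma_p\,(\tilde va_{-t})\,n_{p/T}=(zu_{\xi_0}a_{-t})\,u_{T(\xi(p)-\xi_0)}\,a_{\tau(p)}\,n_{\sigma(p)/T}.
$$
So $\gamma_p$ sends the basepoint of $\tilde va_{-t}$ into a fixed ball of radius $4$. By Fact \ref{margulis}, there are $O(1/\rho)$ possibilities for $\gamma_p$. For each of them, the set of $p$ with $\gamma_p\tilde vn_p\in z\,\cU$ has length at most $2$. Finally, $\varphi\le1$.
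\end{proof}

\subsection*{Regular scales}
Put $\ell=\lfloor\log n\rfloor$.

\begin{defn}
A point $p\in F$ is {\em regular at scale $k$}, where $1\le k\le n$, if
\begin{enumerate}
\item[(a)] $\lambda[p,p+b^{k+1}]\le\Theta^{i+1}\lambda[p,p+b^{k-i}]$ for all integers $0\le i\le k$;
\item[(b)] the forms $m_{p,p+R}$, for $b^{k-\ell}\le R\le\min(b^{k+1},T-p)$, are at distance at most $1/\ell$ from one another.
\end{enumerate}
\end{defn}

\begin{lem}\label{regular}
Outside a set of $\lambda$-measure $o(Z)$, every $p\in F$ is regular at all but at most $\theta\eta n$ scales.
\end{lem}

\begin{proof}
Let $p\in F$ and $c_k=\log\big(\lambda[p,p+b^{k+1}]/\lambda[p,p+b^k]\big)\ge0$. Since $\lambda[p,p+1]\ge e^{-L}/T$, we have
$$
c_0+\dots+c_n\le\log(b^{n+1}Te^L)\le3n\log b .
$$
If (a) fails at scale $k$, then $k$ belongs to an interval of integers on which the average of the $c_i$ exceeds $\log\Theta$. From a finite family of intervals one can extract a family with the same union and with multiplicity at most $2$. So (a) fails at no more than $6n\log b/\log\Theta=\theta\eta n/2$ scales.

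The change of variable $x=\lambda[0,s]$ turns $m_{p,q}(f_l)$ into the ordinary average, over an interval, of a function on $[0,Z]$ bounded by $1$. Let $V(p)$ be the $3$-variation of the path $q\mapsto m_{p,q}$ in $\cP$, for $p<q\le T$. By \eqref{variation} and Minkowski's inequality, $\int_0^TV^2\,d\lambda=O(Z)$. Therefore $V(p)\le\ell$ outside a set of measure $o(Z)$.

Scales that differ by at least $\ell+2$ give disjoint ranges of $R$ in (b). So if $V(p)\le\ell$, then (b) fails at no more than $(\ell+2)\ell^3V(p)^3=o(n)$ scales.
\end{proof}

\subsection*{Choice of a point and a scale}
The next proposition is the only place where \eqref{mass} is used.

\begin{prop}\label{selection}
Let $E=E_j\subset[0,T]$ be measurable sets with $\liminf\lambda(E)/Z>0$. For $j$ large, there are an integer $k\ge\eta n/2$ and three points $p,r^+,r^-\in E\cap F$ of the same class, all regular at scale $k$, such that $T-p\ge b^{k+2}$ and
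\begin{gather}
b^{-k-2}\le\pm\big(\xi(p)-\xi(r^\pm)\big)\le b^{-k-1},\label{neighbour}\\
\lambda[p+b^{k-1},p+b^k]\ge\theta\,\lambda[p,p+b^{k-1}],\label{branch}\\
\lambda[p,p+b^{k-i}]\le(1+\theta)^{-\eta i/2}\,\lambda[p,p+b^k]\qquad(i=0,\dots,k).\label{noatom}
\end{gather}
\end{prop}

\begin{proof}
After removing a set of measure $o(Z)$, we may assume that $E\subset F$ and that all points of $E$ satisfy the conclusion of Lemma \ref{regular}. Write $Z=b^{\alpha n}$ and $Z\rho=b^{\beta n}$. By \eqref{mass}, $\alpha+\beta\ge1+11\eta$.

Say that $p$ {\em branches in time at scale $k$} if it is flanked at height $k$ for the restriction of $\lambda$ to $[0,T]$. In this case $[p,p+b^{k-1}]$ is contained in $[0,T]$ and in the cell of height $k$ containing $p$. Hence \eqref{branch} holds and $T-p\ge b^{k-1}$. Apply Lemma \ref{tree} with $M=1$. Outside a set of measure $2^{-n}Z+b^{-\eta n}Z$, every point branches in time at more than $(\alpha-3\eta)n$ scales.

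For each class, push the restriction of $\lambda$ to the points of $E$ in that class forward by the map $p\mapsto b^{n+2}\xi(p)\in[0,b^n)$. Say that $p\in E$ {\em branches transversally at scale $k$} if its image is flanked at height $n+1-k$ for the measure of its class. By Lemma \ref{separation}, Lemma \ref{tree} applies with $M=O(1/\rho)$. Summing over the classes, the points of $E$ that branch transversally at no more than $(\beta-4\eta)n$ scales have measure at most
$$
2^{-n}Z+O\big(b^{\eta n}\rho^{-1}b^{(\beta-2\eta)n}\big)=o(Z).
$$
Thus, outside a set of measure $o(Z)$, every $p\in E$ branches in both senses at no fewer than $(\alpha+\beta-1-7\eta)n\ge4\eta n$ scales.

Say that $p\in E$ is {\em spoiled at scale $k$} if, in its class and in its transverse cell of height $n+1-k$, the points of $E$ not regular at scale $k$ carry at least a proportion $\theta$ of the mass. The points spoiled at scale $k$ have measure at most $1/\theta$ times that of the points of $E$ not regular at scale $k$. So the mean over $E$ of the number of spoiled scales is at most $\eta n$. On at least half of $E$, this number is at most $2\eta n$.

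We can therefore pick $p\in E$ that branches in both senses at $4\eta n$ scales or more, and is spoiled at no more than $2\eta n$ scales. Among the scales of double branching, discard those at which $p$ is spoiled or not regular. Discard also the at most three scales with $T-p<b^{k+2}$. There remains a set $\mathcal K$ of at least $\eta n$ scales.

Let $k\in\mathcal K$. Each of the two flanks of $p$ in its transverse cell carries at least a proportion $\theta$ of the mass, and $p$ is not spoiled. So each flank contains a point of $E$ that is regular at scale $k$. This gives $r^\pm$ satisfying \eqref{neighbour}.

Finally, as in Pliss's lemma, choose $k\in\{0,\dots,n\}$ maximizing $\#(\mathcal K\cap[1,k])-\eta k/2$. The maximum is at least $\eta n/2$, so $k\ge\eta n/2$. Moreover, $\#(\mathcal K\cap(k-i,k])\ge\eta i/2$ for $0\le i\le k$. Taking $i=1$ shows that $k\in\mathcal K$. Applying \eqref{branch} at every scale of $\mathcal K\cap(k-i,k]$ gives \eqref{noatom}.
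\end{proof}

\section{Proof of Theorems \ref{density} and \ref{equidistribution}}\label{shear}

\subsection*{Shearing}

\begin{prop}\label{limit}
Let $p,r^\pm$ and $k$ be given by Proposition \ref{selection}, and put $R=b^k$. Every accumulation point of the sequence $m_{p,p+R}$ belongs to $\cC$.
\end{prop}

\begin{proof}
We pass to subsequences without further notice. Assume that $m_{p,p+R}\to m$, and put $Y=\lambda[p,p+4R]$.

\smallskip
{\em Step 1: magnification at $p$.} Let $\nu_j$ be the image of $Y^{-1}\lambda|_{[p,p+4R]}$ under $s\mapsto(s-p)/R$. We may assume that $\nu_j$ converges to a probability measure $\nu$ on $[0,4]$. By (a) and \eqref{noatom}, for all $i\ge 0$,
$$
\nu[0,b^{-i}]\ge\Theta^{-i-1}\qquad\text{and}\qquad\nu[0,b^{-i})\le(1+\theta)^{-\eta i/2}.
$$
So $\nu\{0\}=0$, and $0$ is a nonisolated point of $\supp\nu$. Taking $i=k$ in \eqref{noatom} gives $\lambda[p,p+1]=o(Y)$. As $s\mapsto\log\varphi(h^sv)$ is $L$-Lipschitz, we get
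\begin{equation}\label{offset}
\lambda[p-c,p+c]=o(Y)\quad\text{for each fixed }c>0.
\end{equation}

By (b), $m_{p,p+tR}\to m$ for every $t\in(0,4]$. Fix $f\in\F$. Fact \ref{weak} applies to the difference between the measure $Y^{-1}f(h^{p+tR}v)R\,dt$ and $m(f)\nu_j$. Hence, for every continuous map $t\mapsto f_t$ from $[0,4]$ to $\F$,
\begin{equation}\label{product}
\frac1Y\int_0^{4R}f_{s/R}(h^{p+s}v)\,ds\longrightarrow\int m(f_t)\,d\nu(t).
\end{equation}
Indeed, we have just proved this for $f_t=\chi(t)f$ with $\chi$ continuous, and such maps span a dense subspace.

Take $\chi$ with compact support in $(0,4)$ and with $\nu(\chi)>0$. For fixed $s_0$, we have $\chi((s-s_0)/R)-\chi(s/R)\to0$ uniformly in $s$. So \eqref{product} gives $m(f\circ h^{s_0})=m(f)$.

\smallskip
{\em Step 2: comparison with a neighbour.} Let $r$ be either $r^+$ or $r^-$. Write $h^pv=(h^rv)g_j$, where the entries of $g_j$ are as in \eqref{entries}. By \eqref{neighbour}, we may assume that $A_j\to A$ and $RB_j\to\zeta$, with
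$$
e^{-1/10}\le A\le e^{1/10},\qquad e^{-1/10}b^{-2}\le|\zeta|\le e^{1/10}b^{-1}.
$$
The sign of $\zeta$ is $+$ for $r^+$ and $-$ for $r^-$. Let $H_j$ and $w_j$ be associated with $g_j$ by \eqref{shearing}. Since $C_j$ is bounded and $D_j\to1/A$, we have, uniformly for $t\in[0,4]$,
$$
\frac{H_j(Rt)}R\to H(t)=\frac t{A(A+\zeta t)},\qquad w_j(Rt)\to w(t)=2\log(A+\zeta t).
$$
As $b\ge100$, we have $3t/4<H(t)<2t$ and $0<A+\zeta t<6/5$ on $(0,4]$. Formula \eqref{shearing} reads
$$
h^{r+H_j(s)}v=(h^{p+s}v)\,u_{O(1/R)}\,a_{-w_j(s)}.
$$
Let $\chi\in C_c([0,3))$ and $f\in\F$, and make the change of variable $s'=H_j(s)$. The lower limit $s'=0$ corresponds to a bounded value of $s$, which is harmless by \eqref{offset}. From \eqref{product} we obtain
\begin{equation}\label{compare}
\frac1Y\int_0^{3R}\chi\Big(\frac{s'}R\Big)f(h^{r+s'}v)\,ds'\longrightarrow\int\chi(H(t))\,e^{-w(t)}\,m\big(f\circ g^{-w(t)}\big)\,d\nu(t).
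\end{equation}
Taking $f=\varphi$, we see that the images of $Y^{-1}\lambda|_{[r,r+3R)}$ under $s\mapsto(s-r)/R$ converge vaguely on $[0,3)$ to the measure
\begin{equation}\label{nuprime}
\nu'=H_*\big(e^{-w}\,m(\varphi\circ g^{-w})\,\nu\big)\big|_{[0,3)}.
\end{equation}

Since $r$ is in the class of $p$, we have $T-r\ge(T-p)/e\ge3R$. Since $r$ is regular at scale $k$, we may assume that $m_{r,r+tR}$ converges for all $t\in(0,3)$ to one and the same form $m'$. As in Step 1, the left side of \eqref{compare} therefore tends to $\nu'(\chi)\,m'(f)$. This holds for all $\chi$, so by continuity
$$
m\big(f\circ g^{-w(t)}\big)=m\big(\varphi\circ g^{-w(t)}\big)\,m'(f)\qquad\text{for all }f\in\F\text{ and }t\in[0,1]\cap\supp\nu .
$$
The set of $\tau$ such that $f\mapsto m(f\circ g^\tau)$ is proportional to $m$ is a closed subgroup of $\R$. It contains $w(0)-w(t)$ for all $t\in[0,1]\cap\supp\nu$. Now $w$ is injective and $0$ is not isolated in $\supp\nu$, so this subgroup is $\R$. Hence there is $\delta\in\R$ such that $m(f\circ g^\tau)=e^{(\delta-1)\tau}m(f)$ for all $f$ and $\tau$.

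\smallskip
{\em Step 3: the bound on $\delta$.} The density in \eqref{nuprime} is now $(A+\zeta t)^{-2\delta}$. Choose the neighbour for which $\delta\zeta\le0$, so that this density is nondecreasing in $t$. By \eqref{branch}, we have $\nu[b^{-1},1]\ge\theta\,\nu[0,b^{-1})\ge\theta\,\nu[0,b^{-2}]>0$. Therefore
$$
\nu'[0,2)\ge\theta\,(A+\zeta b^{-1})^{-2\delta}\,\nu[0,b^{-2}],\qquad
\nu'[0,b^{-3}]\le(A+\zeta b^{-2})^{-2\delta}\,\nu[0,b^{-2}].
$$
On the other hand, property (a) at the point $r$, with $i=3$, gives $\nu'[0,2)\le\Theta^4\nu'[0,b^{-3}]$. It follows that
$$
2|\delta|\,\big|\log(A+\zeta b^{-1})-\log(A+\zeta b^{-2})\big|\le\log(\Theta^4/\theta).
$$
The difference of logarithms is at least $\frac56|\zeta|(b^{-1}-b^{-2})\ge b^{-3}/2$ in absolute value. So $|\delta|\le\delta_0$, and $m\in\cC$.
\end{proof}

\subsection*{No escape of mass}

\begin{lem}\label{noescape}
The restriction to $C_c(T^1S)$ of any $m\in\cC$ is nonzero, and is therefore a conformal measure.
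\end{lem}

\begin{proof}
The group $\{n_sa_t\}$ acts simply transitively on $\H$. Let $Q$ be the set of its elements $q$ with $|q|\le2$, equipped with the measure $dq$ corresponding to hyperbolic area. For $x\in T^1S$, the basepoints of the vectors $xq$, $q\in Q$, describe the image of a disc of radius $2$ centred at a lift of the basepoint of $x$. If $d(x)\ge2$, this disc contains a disc of radius $1/2$ on which $d\le d(x)-1$.

Let $\psi\in C_c(T^1S)$ satisfy $0\le\psi\le1$ and be equal to $1$ on $\{d\le2\}$. Then, for all $x$,
$$
\int_Q\varphi(xq)\,dq\ \ge\ \mathrm{area}(1/2)\,e^L\,\big(1-\psi(x)\big)\varphi(x).
$$
Apply $m$ to both sides. If $n_sa_t\in Q$, then $|t|\le2$, so the left side gives at most $\mathrm{area}(2)\,e^{2\delta_0+2}$. By \eqref{choiceL}, this forces $m(\psi\varphi)>0$.
\end{proof}

\subsection*{Proof of Theorem \ref{equidistribution}}
Pass to a subsequence along which $m_{0,T}$ converges to some $\mu\in\cP$. We claim that $\mu$ lies in the closed convex hull of $\cC$.

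Suppose not. By the Hahn--Banach theorem, after subtracting a multiple of $\varphi$, there is $f\in\F$ with $\mu(f)>0$ and $m(f)<0$ for all $m\in\cC$. (If $\cC$ were empty, take $f=\varphi$.) As in Riesz's rising sun lemma, put
$$
\Phi(p)=\int_0^pf(h^sv)\,ds,\qquad E=\Big\{p\in[0,T]:\ \Phi(p)=\min_{[p,T]}\Phi\Big\}.
$$
For each $y\in[0,\Phi(T)]$, the last point of $[0,T]$ at which $\Phi=y$ belongs to $E$. Hence
$$
Z\,m_{0,T}(f)=\Phi(T)\le\int_E|\Phi'|\le\|f\|\,\lambda(E),
$$
and so $\liminf\lambda(E)/Z>0$. Apply Proposition \ref{selection} to $E$. Since $p\in E$ and $p+R\le T$, we have $m_{p,p+R}(f)\ge0$. Proposition \ref{limit} then provides $m\in\cC$ with $m(f)\ge0$. This contradiction proves the claim.

As $\cC$ is compact, $\mu$ is the barycentre of a probability measure on $\cC$. By Lemma \ref{noescape}, the restriction of $\mu$ to $C_c(T^1S)$ is a mixture of conformal measures of dimension at most $\delta_0$. By Fact \ref{support}, $\mu(\psi)>0$ whenever $\psi\ge0$ is not identically zero on $\E$. The ratio in the theorem equals $m_{0,T}(f)/m_{0,T}(\psi)$, and so it tends to $\mu(f)/\mu(\psi)$. \qed

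\subsection*{Proof of Theorem \ref{density}}
Apply Theorem \ref{equidistribution} with $v_j=v$. If $\psi\in C_c(T^1S)$ is nonnegative and not identically zero on $\E$, then $\int_0^{T_j}\psi(h^sv)\,ds>0$ for some $j$. So the half-horocycle meets every open set that meets $\E$. \qed

\section{Proof of Theorem \ref{classification}}\label{measures}

Let $\mu$ be a conservative ergodic invariant Radon measure. Fix a nonnegative $\psi\in C_c(T^1S)$, not identically zero on $\E$, with $\mu(\psi)=1$. Call $v$ {\em generic} if, for all $f\in C_c(T^1S)$,
$$
\int_0^Tf(h^sv)\,ds\Big/\int_0^T\psi(h^sv)\,ds\longrightarrow\mu(f)\quad\text{as }T\to+\infty\text{ and as }T\to-\infty .
$$
By Hopf's ratio ergodic theorem, $\mu$-almost every vector is generic.

\subsection*{Rays entering the thin part}
The following lemma is in the spirit of \cite{Ratner,Sar10,LL}. We include a proof because the short loops may be parabolic.

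\begin{lem}\label{thin}
If some generic nonperiodic vector $v$ satisfies $\inf_{T\ge1}\rho(v,T)=0$, then $\mu$ is conformal.
\end{lem}

\begin{proof}
An element of $G$ that is not elliptic and moves $i$ very little is close to the identity. So there are $t_j\to+\infty$ and nontrivial elements $\exp X_j$ of the stabilizer of $v$ in $G$ such that
$$
X_j=\begin{pmatrix}\alpha_j&\beta_j\\ \kappa_j&-\alpha_j\end{pmatrix},\qquad
a_{t_j}X_ja_{-t_j}=\begin{pmatrix}\alpha_j&e^{t_j}\beta_j\\ e^{-t_j}\kappa_j&-\alpha_j\end{pmatrix}\longrightarrow0 .
$$
The stabilizer is discrete, so $|\kappa_j|$ is bounded below for $j$ large. We may assume that $\kappa_j>0$. As $v$ is not periodic, $(\alpha_j,\beta_j)\ne(0,0)$.

Replace $t_j$ by the solution $t$ of $e^{-t}\kappa_j=\max(|\alpha_j|,e^t|\beta_j|)$, and call $\eps_j$ the common value of the two sides. One side decreases with $t$ and the other does not, so this change does not increase the largest entry of $a_{t_j}X_ja_{-t_j}$. Thus $\eps_j\to0$, and still $t_j\to+\infty$. Along a subsequence,
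$$
\eps_j^{-1}a_{t_j}X_ja_{-t_j}\longrightarrow X=\begin{pmatrix}\alpha&\beta\\1&-\alpha\end{pmatrix},\qquad\max(|\alpha|,|\beta|)=1 .
$$
Fix a small $x\in\R$. Taking powers, we find elements $g_j\to\exp(xX)$ that fix $g^{-t_j}v$. Let $H_j,w_j$ and $H_x,w_x$ be associated with $g_j$ and $\exp(xX)$ by \eqref{shearing}, and put $R_j=e^{t_j}$. Then, for $|t|\le1/4$,
\begin{equation}\label{selfshear}
h^{R_jH_j(t)}v=(h^{R_jt}v)\,u_{O(1/R_j)}\,a_{-w_j(t)}.
\end{equation}

Let $Z_j=\int_{-R_j/4}^{R_j/4}\psi(h^sv)\,ds$. Along a subsequence independent of $x$, the measures $Z_j^{-1}\psi(h^{R_jt}v)R_j\,dt$ converge to a nonzero measure $\nu$ on one of the intervals $[0,1/4]$ and $[-1/4,0]$. Call this interval $J$. We have
$$
H_x(t)=t+x(1-2\alpha t-\beta t^2)+O(x^2),
$$
and the coefficient of $x$ is positive for $|t|\le1/4$. So $H_x(J)\subset(-1/4,1/4)$ for all small $x$ of a suitable sign.

By genericity and Fact \ref{weak}, the analogue of \eqref{product} holds on $J$, with $\mu$ in place of $m$, for continuous families $f_t$ supported in a common compact set. Let $f\ge0$ be in $C_c(T^1S)$. Using \eqref{selfshear}, we get
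\begin{align*}
\mu(f)=\lim\frac1{Z_j}\int_{-R_j/4}^{R_j/4}f(h^sv)\,ds&\ \ge\ \lim\frac1{Z_j}\int_{R_jH_j(J)}f(h^sv)\,ds\\
&\ =\ \int_Je^{-w_x(t)}\,\mu\big(f\circ g^{-w_x(t)}\big)\,d\nu(t).
\end{align*}
By Fact \ref{extremal}, $w_x(t)\in\Stab(\mu)$ for $\nu$-almost every $t$, hence for every $t\in\supp\nu$.

Fix such a $t$. The function $x\mapsto e^{w_x(t)/2}$ is analytic, and its first two derivatives at $0$ are $\alpha+\beta t$ and $\alpha^2+\beta$. If both vanished, we would have $\alpha(1-\alpha t)=0$, and then $\alpha=\beta=0$, which is excluded. So this function is not constant, and $\Stab(\mu)$ contains an interval. Hence $\Stab(\mu)=\R$.
\end{proof}

\subsection*{End of the proof}
Let $\mu$ be as in Theorem \ref{classification}, and assume that (1) and (3) fail. There are then a compact set $K$, a number $\eps>0$ and a set of positive measure of vectors $v$ such that $N(v,T,K)\ge T^{1/2+2\eps}$ for arbitrarily large $T$. In particular $\mu$ is not dissipative, so it is conservative. Periodic vectors form a null set, since otherwise ergodicity would give (1). We can therefore choose such a vector $v$ that is generic and nonperiodic.

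If $\inf_T\rho(v,T)=0$, then $\mu$ is conformal by Lemma \ref{thin}. Otherwise \eqref{star} holds for arbitrarily large $T$. By Theorem \ref{equidistribution} and genericity, $\mu$ is then proportional to a mixture of conformal measures. By Fact \ref{extremal}, it is conformal. \qed

\section{Surfaces with critical growth}\label{example}

We now prove Theorem \ref{sharp}. Let $(e_1,e_2)$ be the standard basis of $\R^2$. The map $g\mapsto ge_2$ identifies the space of horocycles $G/\{n_s\}$ with $(\R^2\setminus\{0\})/\pm1$. The geodesic flow acts on this space by dilations. The horocycle corresponding to $V=(X,Y)$ is based at the {\em slope} $z=X/Y\in\partial\H$. Invariant Radon measures on $T^1S$ correspond to $\Gamma$-invariant Radon measures on this space, and the correspondence respects ergodicity.

\subsection*{A Schottky group}
Put $T_0=1$ and, for $k\ge1$,
$$
c_k=100^k,\quad q_k=2^{k^2},\quad D_k=c_kq_kT_{k-1},\quad E_k=c_k^2D_k,\quad T_k=q_kE_k .
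$$
For $0\le j<q_k$, let $\gamma_{k,j}=u_{j/D_k}\,n_{jE_k}$. For $j\ge1$, the elements $\gamma_{k,j}^{\pm1}$ are called {\em letters of level $k$}, and the $\gamma_{k,j}$ are called {\em positive}. The {\em target} of $\gamma_{k,j}^{\pm1}$ is the interval $J^\pm_{k,j}$, where
$$
J^+_{k,j}=\Big\{z:\ \Big|z-\frac j{D_k}\Big|\le\frac1{c_kD_k}\Big\},\qquad
J^-_{k,j}=\Big\{z:\ \Big|\frac1z+jE_k\Big|\le c_kD_k\Big\}.
$$
The targets of level $k$ lie in $\{1/T_k\le|z|\le1/(c_kT_{k-1})\}$, with the $J^+_{k,j}$ to the right of $0$ and the $J^-_{k,j}$ to the left. All targets are pairwise disjoint, and $\gamma_{k,j}^{\pm1}$ maps the complement of $J^\mp_{k,j}$ into $J^\pm_{k,j}$. So the positive letters freely generate a discrete group $\Gamma_0$. Its limit set contains $0$.

Let $\Sigma$ be the set of sequences $\omega=(\omega_k)$ with $0\le\omega_k<q_k$ for all $k$, and $\omega_k\ne0$ for all large $k$. It has full measure for the product $\mathbb P$ of the uniform probability measures. Two sequences are {\em equivalent} if they differ in finitely many places.

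The matrices $W_l=W_l(\omega)=\gamma_{1,\omega_1}\cdots\gamma_{l,\omega_l}$ satisfy
\begin{equation}\label{recursion}
W_le_2=W_{l-1}e_2+\frac{\omega_l}{D_l}W_{l-1}e_1,\qquad W_le_1=W_{l-1}e_1+\omega_lE_l\,W_le_2 .
\end{equation}
By induction, $\|W_le_2-W_{l-1}e_2\|\le2/c_l$ and $\|W_le_1\|\le2T_l$. So the vectors $W_le_2$ stay within $0.03$ of $e_2$, and converge to a vector $V(\omega)$. Its slope lies in the limit set of $\Gamma_0$. Let $\cW=V(\Sigma)$. If $\omega$ and $\omega'$ agree beyond the index $l$, then
\begin{equation}\label{tail}
W_l(\omega')W_l(\omega)^{-1}V(\omega)=V(\omega').
\end{equation}

\begin{lem}\label{schottky}
The map $V$ is injective, and the group $\Gamma=\Gamma_0$ has the following properties.
\begin{enumerate}
\item[(i)] If $\gamma\in\Gamma$ and $\gamma V(\omega)$ has the same slope as $V(\omega')$, then $\gamma V(\omega)=V(\omega')$, and $\omega$ is equivalent to $\omega'$.
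\item[(ii)] Every vector of $\Gamma\cW$ has norm at least $1/2$. For each $r$, the vectors of $\Gamma\cW$ of norm at most $r$ lie in finitely many translates $\gamma\cW$.
\end{enumerate}
\end{lem}

\begin{proof}
The {\em word} of $\omega$ is the sequence of letters $\gamma_{k,\omega_k}$ with $\omega_k\ne0$. Any vector of $\Gamma_0\cW$ can be written
\begin{equation}\label{word}
\sigma_1\cdots\sigma_l\,V(\omega),
\end{equation}
where the letters $\sigma_1,\dots,\sigma_l$, followed by the word of $\omega$, form an infinite reduced word. This infinite word determines the vector. It can also be read from the slope $z$: its first letter $\sigma$ is the one whose target contains $z$, the next is obtained in the same way from $\sigma^{-1}z$, and so on. Multiplication by $\gamma\in\Gamma_0$ changes only a finite prefix of the word. This proves the injectivity of $V$ and (i).

Let $V=(X,Y)$ have slope $z$ in some target. Put $\hgt V=|Y|$ if this target is some $J^+_{k,j}$, and $\hgt V=|Y|/(c_kj)$ if it is $J^-_{k,j}$. Apply to $V$ a letter $\sigma$ of level $k$, with $z$ not in the target of $\sigma^{-1}$. The letter $\gamma_{k,j}$ multiplies $Y$ by $1+jE_kz$, and $\gamma_{k,j}^{-1}$ multiplies $Y$ by $1-jE_k(z-j/D_k)$.

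Call the step {\em descending} if $\sigma$ is positive and $z$ lies in a target of level greater than $k$. In this case $|jE_kz|\le1/c_{k+1}$, so $\hgt(\sigma V)\ge(1-1/c_{k+1})\hgt V$. In the three remaining cases, we claim that $\hgt(\sigma V)\ge\frac14c_k\hgt V$.
\begin{itemize}
\item If $\sigma=\gamma_{k,j}^{-1}$, then $|z-j/D_k|\ge1/(2D_k)$, so $|Y|$ is multiplied by at least $jc_k^2/4$.
\item If $\sigma=\gamma_{k,j}$ and $z\in J^-_{k,j'}$ with $j'\ne j$, then $|1/z+jE_k|\ge E_k/2$ and $|1/z|\le2j'E_k$. So $|Y|$ is multiplied by at least $1/(4j')$.
\item If $\sigma=\gamma_{k,j}$ and $z$ lies in some $J^+_{k,j'}$ or in a target of lower level, then $|z|\ge1/(2D_k)$. So $|Y|$ is multiplied by at least $c_k^2/4$.
\end{itemize}
The claim follows in each case from the definition of $\hgt$.

Now take $l$ minimal in \eqref{word}, and apply $\sigma_l,\dots,\sigma_1$ in turn. The first step is not descending, for otherwise $\sigma_l$ could be absorbed in $\omega$. Along a run of descending steps the levels strictly decrease, so the run loses at most a factor $2$. Hence the norm of \eqref{word} is at least $\frac12\prod(c_k/8)$, where the product is over the nondescending steps and $k$ is the level of the step. If this norm is at most $r$, then the number and the levels of the nondescending steps are bounded. So are the lengths and the levels of the descending runs. This leaves finitely many words $\sigma_1\cdots\sigma_l$, and proves (ii).
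\end{proof}

\subsection*{A group of the first kind}
We enlarge $\Gamma_0$ while preserving (i) and (ii). Let $(O_i)_{i\ge1}$ be a basis of open intervals of $\partial\H$. Suppose that a torsion-free discrete group $\Gamma_{i-1}\supset\Gamma_0$ with properties (i) and (ii) has been built. If $O_i$ meets its limit set, put $\Gamma_i=\Gamma_{i-1}$.

Otherwise, choose a closed interval $I\subset O_i$ whose $\Gamma_{i-1}$-translates are pairwise disjoint. The most contracted directions of the elements of $\Gamma_{i-1}$ accumulate only on the limit set. So there is $c\in(0,1)$ such that $\|\gamma V\|\ge c\|\gamma\|\|V\|$ for all $\gamma\in\Gamma_{i-1}$ and all $V$ with slope in $I$. Put $M=2i/c$. Let $\beta$ be a large power of a hyperbolic element with both fixed points in the interior of $I$. Then, for $m\ne0$ and $V$ with slope outside $I$, the vector $\beta^mV$ has slope in $I$ and norm at least $M^{|m|}\|V\|$.

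By Klein's combination theorem, $\Gamma_i=\langle\Gamma_{i-1},\beta\rangle$ is discrete, and is the free product of $\Gamma_{i-1}$ and $\langle\beta\rangle$. Write an element of $\Gamma_i\setminus\Gamma_{i-1}$ in normal form, $g=\gamma_l\beta^{m_l}\cdots\gamma_1\beta^{m_1}\gamma_0$. For $V\in\cW$, the slope of $gV$ lies in $\gamma_lI$, hence outside the limit set of $\Gamma_{i-1}$. Moreover,
$$
\|gV\|\ge\|\gamma_0V\|\prod_{j=1}^lc\,\|\gamma_j\|\,M^{|m_j|}\ge i .
$$
The first observation shows that $\Gamma_i$ satisfies (i), and the second that it satisfies (ii).

Let $\Gamma=\bigcup_i\Gamma_i$. Since $\|gV\|\ge i$ for $g\in\Gamma_i\setminus\Gamma_{i-1}$, the group $\Gamma$ is discrete and satisfies (i) and (ii). It is torsion-free, and its limit set meets every $O_i$. So $S=\Gamma\backslash\H$ is of the first kind.

\subsection*{Proof of Theorem \ref{sharp}}
By (i) and \eqref{tail}, the $\Gamma$-orbit relation on $\cW$ is the equivalence of sequences. The measure $\mathbb P$ is nonatomic, and it is invariant and ergodic for this relation. So $V_*\mathbb P$ extends uniquely to an ergodic $\Gamma$-invariant measure on $\Gamma\cW$, which is a Radon measure by (ii). Let $\mu$ be the corresponding measure on $T^1S$. It gives no mass to any single orbit.

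By (i), the set $\Gamma\cW$ is disjoint from all its nontrivial dilates. So $g^t_*\mu$ is singular to $\mu$ for $t\ne0$. By (ii), the $\Gamma$-orbit of a vector of $\cW$ avoids a neighbourhood of $0$. So $\mu$-almost no horocycle is dense.

It remains to count the returns. Write $V(\omega)=(X(\omega),Y(\omega))$ and
$$
g(\omega)=\begin{pmatrix}1/Y(\omega)&X(\omega)\\0&Y(\omega)\end{pmatrix}.
$$
These matrices lie in a compact set $K_0\subset G$. Let $K$ be the image in $T^1S$ of $K_0\{n_s:0\le s\le1\}$, and let $v$ be the image of $g(\omega)$.

Take $l$ so large that $\omega_l\ne0$. Let $\omega'$ agree with $\omega$ beyond $l$, with $\omega'_l=0$ and with $\omega'_1,\dots,\omega'_{l-1}$ arbitrary. By \eqref{tail}, there is a real number $s$ such that
$$
W_l(\omega)^{-1}g(\omega)\,n_s=W_l(\omega')^{-1}g(\omega').
$$
Comparing the lower left entries, and using \eqref{recursion}, we get
$$
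s\,Y_*=\sum_{k\le l}\omega_kE_k\frac{Y_k(\omega)}{Y(\omega)}-\sum_{k<l}\omega'_kE_k\frac{Y_k(\omega')}{Y(\omega')} .
$$
Here $Y_k$ is the second coordinate of $W_ke_2$, and $Y_*$ is that of $W_l(\omega)^{-1}V(\omega)\in\cW$. All the numbers $Y,Y_k,Y_*$ lie in $[0.97,1.03]$. We also have $\sum_{k\le l}(q_k-1)E_k\le T_l$ and $E_l\ge100\,T_{l-1}$. Therefore $0<s\le2T_l$.

The $q_1\cdots q_{l-1}$ choices of $\omega'$ give distinct elements $\gamma\in\Gamma$ with $\gamma g(\omega)n_s\in K_0$. By discreteness, only a bounded number of them have $s$ in a given interval of length $1$. So there is $c>0$ such that, for all large $l$,
$$
N(v,2T_l+1,K)\ge c\,q_1\cdots q_{l-1}.
$$
Now $\log_2(q_1\cdots q_{l-1})=\frac13l^3+O(l^2)$, whereas $\log_2T_{l+1}=\frac23l^3+O(l^2)$. Hence $N(v,T,K)\ge T^{1/2-o(1)}$. This property is constant along horocycles, so it holds $\mu$-almost everywhere. In particular, $\mu$ is conservative.

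Since $\mu$ is neither periodic nor conformal, Theorem \ref{classification} gives the matching upper bound. For the same reason, Lemma \ref{thin} gives $\inf_T\rho(v,T)>0$ almost everywhere. \qed

\medskip
We leave two problems open.

\begin{question}\rm
\begin{enumerate}
\item Can the bound $T^{1/2+o(1)}$ in Theorem \ref{classification} be replaced by $o(\sqrt T)$?
\item On hyperbolic manifolds of dimension $d$, is $(d-1)/2$ the threshold for the growth of returns in horospherical balls?
\end{enumerate}
\end{question}

\end{document}
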